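# Almost fixed-point-free automorphisms of arbitrary order and the Fitting height

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ admit an automorphism of order $n$ with $m$ fixed points. We prove that $G$ has a characteristic subgroup of $(m,n)$-bounded index whose Fitting height is at most $4\alpha^2$, where $\alpha$ is the number of prime factors of $n$. No coprimeness is assumed. This proves a conjecture stated by Khukhro. For soluble groups we prove a similar result when only the rank of the fixed-point subgroup is bounded. It follows that a periodic locally soluble group containing an element with Chernikov centralizer has a finite normal series with locally nilpotent factors.

## 1. Introduction

Groups are finite except in Corollary D. We write $F_k(G)$ for the terms of the Fitting series and $h(G)$ for the Fitting height. A group has *rank* at most $r$ if all its finitely generated subgroups are $r$-generated. The phrase "$(a,b,\dots)$-bounded" means bounded above in terms of $a,b,\dots$ only.

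Throughout, $A=\langle\varphi\rangle$ is a cyclic group of order $n>1$ acting on $G$, not necessarily faithfully. Let $\alpha$ and $\omega$ be the numbers of prime factors of $n$, counted with and without multiplicity. Put
$$\beta=\min\{4\alpha^2,\ 6\omega\alpha\}.$$

### Previous results

Suppose that $|C_G(A)|=m$. Hartley [H] proved that the soluble radical of $G$ has $(m,n)$-bounded index. For soluble $G$ the following was known.

* If $(|G|,n)=1$, then $|G:F_{2\alpha+1}(G)|$ is $(m,n)$-bounded (Hartley and Isaacs [HI]).
* If $n$ is a prime power, then $|G:F_{\alpha}(G)|$ is $(m,n)$-bounded (Hartley and Turau [HT]).
* If $m=1$, Dade [D] gave a bound for $h(G)$ exponential in $\alpha$. Jabara [J] improved it to $7\alpha^2$; see [GE] for a recent account.
* In general, $h(G)$ is $(m,n)$-bounded. Hartley and Khukhro proved this independently for $\omega=2$ (see [K1]). Khukhro [K2] proved it for all $n$ in 2025, solving Hartley's Problem 13.8(a) in the Kourovka Notebook [Ko].

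Khukhro [K2] conjectured that there is always a subgroup of $(m,n)$-bounded index whose Fitting height is bounded in terms of $n$ alone, or even of $\alpha$ alone. He notes that, without coprimeness, this was known only for prime powers $n$.

Suppose instead that $C_G(A)$ has rank $r$ and $G$ is soluble. For coprime actions, Khukhro and Mazurov [KM] obtained a subgroup of $(n,r)$-bounded index with Fitting height at most exponential in $\alpha$. Khukhro and Shumyatsky [KS, Corollary 5.2] improved the height to $4^\alpha+2\alpha-1$. These results, like [HI], allow any soluble coprime group of automorphisms.

### New results

**Theorem A.** *If $|C_G(A)|\le m$, then $|G:F_\beta(G)|$ is $(m,n)$-bounded.*

This proves the conjecture in its stronger form.

**Theorem B.** *If $G$ is soluble and $C_G(A)$ has rank at most $r$, then $|G:F_{2\beta+1}(G)|$ is $(n,r)$-bounded.*

For cyclic groups of automorphisms, this removes the coprimeness hypothesis from [KM, KS] and replaces the exponential height by a quadratic one. The proof also improves the constant in the bound $7\alpha^2$.

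**Corollary C.** *If $G$ is soluble and $C_G(A)=1$, then $h(G)\le\beta\le4\alpha^2$.*

**Corollary D.** *Let $G$ be a periodic locally soluble group containing an element of order $n$ whose centralizer has finite rank, for instance is a Chernikov group. Then $G$ has a normal subgroup of finite index with a normal series of length at most $2\beta+1$ whose factors are locally nilpotent. In particular, $G$ has a finite normal series with locally nilpotent factors.*

The Chernikov case answers part (b) of Problem 13.8 in [Ko], which is cited here from memory.

Our index bounds come from a compactness argument and are not explicit. The classification of finite simple groups is used only through [H], to reduce Theorem A to soluble groups.

### Method

The proof of Proposition 6.1 resembles the scheme that Khukhro and Shumyatsky [KS] developed for Engel sinks. They control the fixed points one Fitting layer at a time, through coprime actions on that layer, at a cost that may depend on the height. They handle rank hypotheses by passing to a section of bounded exponent, where bounded rank becomes bounded order. We use this second device in §6 to deduce Theorem B from Theorem A, and a similar step occurs in §3.

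That scheme relies on the Hartley–Isaacs theorem, which requires coprimeness. Our main task is to prove a non-coprime substitute for its representation-theoretic part (Theorem 4.3). The difficult case is that of $p$-groups with $p\mid n$. It rests on Theorem 3.1, which finds large abelian sections without any bound on the derived length.

## 2. Preliminaries

We write $GA$ for the semidirect product and $A_\pi$ for the Hall $\pi$-subgroup of $A$. Modules are right modules. We use freely the standard facts on Hall subgroups and coprime action. We also use the inequality $|C_{G/N}(a)|\le |C_G(a)|$, valid for any automorphism $a$ and any $a$-invariant normal subgroup $N$.

We need the following results.

**(HI)** [HI, Theorem B]. If $G$ is soluble, $(|G|,n)=1$, and $V$ is an irreducible $\mathbb C[GA]$-module with $C_V(A)\ne0$, then $\dim V\le\delta(n)\dim C_V(A)$ for a function $\delta$ of $n$.

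**(T)** [T]. If a soluble group of composition length $k$ acts coprimely on a soluble group $G$ with fixed-point subgroup $C$, then $h(G)\le h(C)+2k$.

**(FS)** (Fong–Swan; [S, Theorem 38]). Over a sufficiently large field of characteristic $p$, every irreducible module of a soluble group is the reduction of a lattice in an irreducible module of characteristic zero.

**(R)** (See [KS, Lemmas 2.3, 2.4 and 2.6].) The rank of a soluble group exceeds the maximum rank of its Sylow subgroups by at most one. A $p$-group of automorphisms of an abelian $p$-group of rank $r$ has $r$-bounded rank. A group of rank $r$ and exponent $e$ has $(r,e)$-bounded order.

**(L)** (Jordan, Mal'cev; see [W].) A finite linear group of degree $d$ has an abelian normal subgroup of $d$-bounded index if the field is $\mathbb C$. The same holds if the field is finite and the group is soluble and completely reducible.

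**(CW)** (Chevalley–Warning.) Polynomials over $\mathbb F_p$ without constant terms have a common non-trivial zero if the number of variables exceeds the sum of their degrees.

**Lemma 2.1.** *Let $G$ be soluble and let $C_G(A)$ have rank at most $r$.*

(a) *If $P$ is an $A$-invariant $p$-subgroup, then $C_P(A_{p'})$ has $(n,r)$-bounded rank.*

(b) *If $N$ is an $A$-invariant normal subgroup, then $C_{G/N}(A)$ has $(n,r,h(N))$-bounded rank.*

*Proof.* (a) Let $M$ be a maximal abelian normal subgroup of the $p$-group $S=C_P(A_{p'})A_p$. On $\Omega_1(M\cap P)$, a generator of $A_p$ has at most $r$ Jordan blocks, each of size at most $n$. So $M$ has rank at most $nr+1$. Since $S/M$ embeds in $\operatorname{Aut}M$, the claim follows from (R).

(b) By induction we may assume that $N$ is nilpotent. Fixed points lift from the quotient by a normal subgroup of order prime to $n$. So it suffices to treat a $p$-group $N$ with $p\mid n$. Since $C_{G/N}(A_{p'})\cong C_G(A_{p'})/C_N(A_{p'})$, we may also assume that $A=A_p$.

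Let $X/N=C_{G/N}(A)$. Every subgroup between $N$ and $X$ is $A$-invariant. By (a), a Sylow $p$-subgroup of $X$ has bounded rank, and hence so does $N$. Let $Q$ be a Sylow $q$-subgroup of $X$ with $q\neq p$. Then $Q/C_Q(N)$ acts faithfully on $N/\Phi(N)$, so it has bounded order. The subgroup $C_Q(N)=O_q(NQ)$ is $A$-invariant, so $[C_Q(N),A]\le Q\cap N=1$. Thus $Q$ has bounded rank, and (R) applies. ∎

By a *chief factor* of $G$ we always mean a chief factor of $GA$ lying inside $G$. It is *central* if $G$ centralizes it.

**Definition.** Let $\pi$ be a set of primes. A soluble group $G$ is *$\pi$-tame* if every chief factor that is a $\pi$-group and has a non-trivial $A$-fixed point is central. It is *tame* if this holds with $\pi$ the set of all primes.

These properties pass to $A$-invariant subgroups and quotients, because a fixed-point-free automorphism remains fixed-point-free on invariant sections. Let $\pi(n)$ be the set of prime divisors of $n$.

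**Lemma 2.2.** *A $\pi(n)$-tame group has a Hall system all of whose members are $A$-invariant.*

*Proof.* It suffices to find an $A$-invariant Hall $p'$-subgroup for each $p$, since the intersections of these subgroups form a Hall system.

Let $N$ be a minimal $A$-invariant normal subgroup. By induction $G/N$ has an invariant Hall $p'$-subgroup $J/N$. We may assume that $N$ is a $p$-group. Let $H$ be a complement to $N$ in $J$.

If $p\nmid n$, intersect $J$ with a Hall $p'$-subgroup of $JA$ containing $A$. If $N$ is central, then $H$ is characteristic in $J$. Otherwise $C_N(\varphi)=1$, and we argue as in [K2]. We have $H^\varphi=H^v$ for some $v\in N$, and $v=u^{-1}u^\varphi$ for some $u\in N$. Then $H^{u^{-1}}$ is invariant. ∎

## 3. Large abelian sections of $p$-groups

**Convention.** In this section and in the proof of Proposition 4.2 we work with sequences of groups and modules, suppressing the index. Fix a non-principal ultrafilter on the indices. Assertions are meant to hold on a set of indices belonging to the ultrafilter.

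A sequence of non-negative integers is *bounded* if it is constant on such a set. Otherwise it tends to infinity along the ultrafilter, and is *unbounded*. "Fixed" means independent of the index. A choice among finitely many fixed possibilities can always be taken to be fixed.

**Theorem 3.1.** *Fix a prime $p$, an integer $\rho$, a finite abelian group $E$, and a cyclic $p'$-subgroup $B\le E$. Suppose that $E$ acts on a $p$-group $P$ and that $C_P(B)$ has rank at most $\rho$. Let $K\le P$ be an $E$-invariant subgroup of unbounded index. Then there is an $E$-invariant subgroup $R\le P$ such that $R'\le K$ and $|R:R\cap K|$ is unbounded.*

*Proof.* Put $\iota(R)=|R:R\cap K|$. Call $R$ *large* if it is $E$-invariant and $\iota(R)$ is unbounded. If $S\le R$, then $\iota(S)\le\iota(R)$, with equality exactly when $R=(R\cap K)S$.

We may replace $(P,K)$ by $(R,R\cap K)$ for any large $R$. We may also factor out the normal core of $K$. When this core is trivial, a normal subgroup $N$ embeds in a direct power of the symmetric group of degree $\iota(N)$. In that case
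$$N\trianglelefteq P\text{ and }\iota(N)\text{ bounded}\quad\Longrightarrow\quad N\text{ has bounded class and exponent}.\tag{1}$$

**Step 1. There are a large $R$ and a fixed $s$ with $\gamma_{s+1}(R)\le K$.**

Use induction on $b=|B|$. If $C_P(B_0)$ is large for some $1\ne B_0\le B$, apply the induction hypothesis to it, with $E/B_0$ and $B/B_0$. Otherwise the number
$$\sigma(R)=\prod_{1\ne B_0\le B}\iota(C_R(B_0))$$
is bounded for every $E$-invariant $R$. For $b=1$ the product is empty, and the argument below covers this case too.

Replace $P$ by a large subgroup with the least value of $\sigma$, and factor out the core of $K$. By coprime action, every large subgroup $R$ now satisfies $\sigma(R)=\sigma(P)$.

Write $\gamma_j=\gamma_j(P)$ and let $c$ be the class of $P$. Suppose that Step 1 fails. Then $c$ is unbounded. Since $\gamma_{\lfloor c/s\rfloor+1}$ has class less than $s$,
$$\iota(\gamma_{\lfloor c/s\rfloor+1})\text{ is bounded for each fixed }s\geq2.\tag{2}$$

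Let $i\le c+1$ be maximal with $\sigma(\gamma_i)=\sigma(P)$. Then $\gamma_{i+1}$ is not large. The normal subgroup
$$N=\gamma_{i+1}\prod_{1\ne B_0\le B}C_{\gamma_i}(B_0)$$
satisfies $\iota(N)\le\iota(\gamma_{i+1})\sigma(P)$. By (1), its class is at most a fixed number $t$. For $1\ne B_0\le B$, the choices of $i$ and $N$ give
$$C_{\gamma_j}(B_0)\le (K\cap\gamma_j)\gamma_{j+1}\ \text{ if }j<i,\qquad C_{\gamma_j}(B_0)\le N\ \text{ if }j\ge i.\tag{3}$$

Let $\zeta$ be a primitive $b$-th root of unity over the $p$-adic integers $\mathbb Z_p$. Form the associated Lie algebra
$$L=\bigoplus_{j=1}^cL_j,\qquad L_j=(\gamma_j/\gamma_{j+1})\otimes_{\mathbb Z_p}\mathbb Z_p[\zeta].$$
Let $\mathfrak k$ and $\mathfrak n$ be the graded subalgebras spanned by the images of the subgroups $K\cap\gamma_j$ and $N\cap\gamma_j$, respectively.

Each $L_j$ is the direct sum of the eigenspaces of a fixed generator of $B$. An element of the $\zeta^k$-eigenspace of $L_j$ is called *homogeneous*, of *degree* $j$ and *weight* $k\in\mathbb Z/b$. We have three facts.

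(i) *A homogeneous element whose weight is not a unit of $\mathbb Z/b$ lies in $\mathfrak k$ or in $\mathfrak n$.* It is fixed by some $B_0\ne1$, so this follows from (3).

(ii) *A Lie product with more than $t$ entries from $\mathfrak n$ is zero.* This holds because $N$ is normal of class at most $t$.

(iii) *At most $f$ degrees greater than $c/2$ contain non-zero elements of weight $0$, where $f$ is fixed.* Indeed, $M=\gamma_{\lfloor c/2\rfloor+1}$ is abelian, and it has bounded exponent by (1) and (2). Hence $C_M(B)$, having rank at most $\rho$, has bounded order.

Let $\Delta=\{j: L_j\not\subseteq\mathfrak k\}$. Since $K$ has trivial core, $c\in\Delta$. We claim that every integer $w$ with $c/2<w\le c$ can be written as
$$w=d_0-d_1-\dots-d_l,\qquad d_j\in\Delta,\qquad 0\le l\le l_0:=t+b^2(f+1).\tag{4}$$

Since $L_c=[L_w,L_1,\dots,L_1]$, there is a left-normed product
$$[v,x_1,\dots,x_l]\notin\mathfrak k$$
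of homogeneous elements with $v\in L_w$. Choose one with $l\geq0$ minimal.

By the Jacobi identity, interchanging $x_j$ and $x_{j+1}$ changes this product by a shorter one, with $[x_j,x_{j+1}]$ as a single entry. The shorter product lies in $\mathfrak k$. So every reordering of the $x_j$ gives a product outside $\mathfrak k$. Moving $x_j$ to the last place and using minimality again, we see that $x_j\notin\mathfrak k$. Thus the degree $d_j$ of $x_j$ lies in $\Delta$. So does the degree $d_0$ of the whole product.

By (i) and (ii), at most $t$ of the $x_j$ have non-unit weight. Suppose that some unit weight occurs at least $b(f+1)$ times. Put these entries first. Then at least $f+1$ initial segments of the product have weight $0$. They are non-zero and have distinct degrees greater than $c/2$, contrary to (iii). This proves (4).

Let $\Delta^*\subseteq[0,1]$ be the set of all limits, along the ultrafilter, of sequences $d/c$ with $d\in\Delta\cup\{0\}$. The number of elements of $\Delta$ exceeding $c/s$ is at most $\log_p\iota(\gamma_{\lfloor c/s\rfloor+1})$. By (2), the set $\Delta^*\cap(1/s,1]$ is finite for every $s$. Hence $\Delta^*$ is countable.

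Now take any real $\xi\in(1/2,1)$. Apply (4) to $w=\lceil\xi c\rceil$, divide by $c$, and pass to the limit. We obtain $\xi=\xi_0-\xi_1-\dots-\xi_{l_0}$ with all $\xi_j\in\Delta^*$. So the interval $(1/2,1)$ is countable. This contradiction proves Step 1.

**Step 2. One can take $s=1$.**

Take $s$ minimal in Step 1 and suppose that $s\ge2$. If $R$ is large and $\gamma_{s+1}(R)\le K$, then $\gamma_s(R')\le K$, so $R'$ is not large. In particular, $\iota(\gamma_s(R))$ is bounded. Choose such an $R$ with this number minimal, replace $P$ by $R$, and factor out the core of $K$.

Now $Y=\gamma_s(P)$ is a non-trivial central subgroup of bounded order, and $Y\cap K=1$. The abelian group $T=P/KP'$ has unbounded order. Commutation induces a multilinear map
$$\theta:(P/\Phi(P))^s\longrightarrow Y/Y^p.$$
Choose $v_1,\dots,v_k\in P/\Phi(P)$, with $k\ge0$ maximal, subject to two conditions:

* their images in $T/T^p$ are linearly independent;
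* $\theta$ vanishes on $U^s$, where $U$ is the $E$-submodule they generate.

Let $U_1\le P/\Phi(P)$ be a subspace mapping isomorphically onto a complement to the span of their images in $T/T^p$. For $v\in U_1$, consider the condition that $\theta$ vanish on the submodule generated by $U$ and $v$. It amounts to at most $((k+1)|E|)^s\dim(Y/Y^p)$ polynomial equations in $v$, of degree at most $s$ and without constant terms. By the maximality of $k$, they have no non-zero solution. So (CW) gives
$$\dim(T/T^p)\le k+s((k+1)|E|)^s\dim(Y/Y^p).$$
Since $|T|$ is unbounded, $p^k|T^p|$ is unbounded.

Let $R_1$ be the preimage of $U$ in $P$. Then $\iota(R_1)\ge p^k|T^p|$, so $R_1$ is large. But $\gamma_s(R_1)\le Y^p<Y$, contrary to the choice of $R$. ∎

## 4. Modules with a small non-zero fixed space

**Lemma 4.1.** *Let $H\le GL(W)$ be a finite primitive irreducible complex linear group. Suppose that $H$ has a normal $p$-subgroup $Q$ with $H/Q$ cyclic of order dividing $n$. Then $\dim W\le np^{2n}$.*

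*Proof.* Every abelian normal subgroup of $H$ consists of scalars. Put $Z=Z(Q)$ and $X/Z=\Omega_1(Z(Q/Z))$. Commutation gives an $H$-invariant alternating $\mathbb F_p$-form on $X/Z$.

Let $g$ generate $H$ modulo $Q$. If $\dim X/Z>2n$, then (CW) gives $v\ne0$ with $(v,v^{g^i})=0$ for $1\le i\le n$. The conjugates of $v$ span a totally isotropic subspace. Its preimage is a non-scalar abelian normal subgroup, which is impossible. So $|X/Z|\le p^{2n}$.

Since $Z(X)=Z$, the normal subgroup $C_Q(X)/Z$ of $Q/Z$ meets $X/Z$ trivially, and is therefore trivial. Hence $Q/Z$ embeds in $\operatorname{Hom}(X/Z,Z)$. It follows that $\dim W\le|H:Z|\le np^{2n}$. ∎

**Proposition 4.2.** *Let $A$ act on a $p$-group $P$, with $C_P(A_{p'})$ of rank at most $\rho$. If $V$ is an irreducible $\mathbb C[PA]$-module with $0<\dim C_V(A)\le d$, then $\dim V$ is $(p,n,\rho,d)$-bounded.*

*Proof.* Otherwise take a sequence of examples with $p,n,\rho,d$ fixed and $\dim V\to\infty$, and use the convention of §3.

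Write $V$ as induced from a primitive module of a subgroup. Then $V$ is a direct sum of subspaces, called *blocks*, which $PA$ permutes transitively. By Lemma 4.1 the blocks have bounded dimension, so their number is unbounded.

Let $A_W$ be the stabilizer in $A$ of a block $W$. Call $W$ *special* if $C_W(A_W)\ne0$. Summing over representatives of the $A$-orbits of blocks, we have
$$\dim C_V(A)=\sum_W\dim C_W(A_W).$$
So the number of special blocks lies between $1$ and $nd$. Choose a special block $W$. We shall find unboundedly many others.

*An abelian group of permutations of blocks.* Put $W^*=\sum_{g\in A}Wg$. Let $K_0\le P$ be the subgroup stabilizing each block $Wg$, $g\in A$. Apply (L) and intersect $A$-conjugates. This gives an $A$-invariant subgroup $K$ of bounded index in $K_0$ that induces an abelian group on $W^*$. For every $A$-invariant $R\le P$, the orbit $WR$ of blocks satisfies
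$$|WR|\le|R:R\cap K|\le|K_0:K|\,|WR|^n.\tag{5}$$
In particular, $|P:K|$ is unbounded.

Apply Theorem 3.1 with $E=A$ and $B=A_{p'}$. It gives an $A$-invariant $R$ such that $N=R\cap K$ contains $R'$ and $T=R/N$ has unbounded order. Choose $A_0\le A$ maximal with $|C_T(A_0)|$ unbounded, and replace $R$ by the preimage of $C_T(A_0)$. Now $A_0$ centralizes $T$, and $|C_T(g)|$ is bounded for each $g\in A\setminus A_0$. Being normal in $R$, the group $N$ stabilizes every block $Wgx$ with $g\in A$ and $x\in R$.

Suppose that $g\in A\setminus A_0$ stabilizes some block in $WR$. Let $S\ge N$ be the stabilizer of that block in $R$. Then the number of blocks in $WR$ stabilized by $g$ is $|C_{R/S}(g)|\le|C_T(g)|$, which is bounded. On the other hand, for $g\in A_0$ and $x\in R$ we have $Wxg=Wgx$. Write $A_0\cap A_W=\langle a\rangle$. We have proved:
$$\text{all but boundedly many blocks in }WR\text{ have stabilizer }\langle a\rangle\text{ in }A.\tag{6}$$

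It remains to find unboundedly many blocks in $WR$ in which $a$ fixes a non-zero vector.

*A second application of Theorem 3.1.* The subgroup $N\langle a\rangle$ is normal in $RA$, and its derived subgroup is $N'[N,a]$. Let bars denote images modulo this derived subgroup.

Let $M_1$ be generated by the $R$-conjugates of $\bar a$. It is abelian of exponent dividing $n$, and both $T$ and $A$ act on it. Put
$$M=M_1\cap\bar N,\qquad C=C_N(W^*),\qquad M_0=M\cap\bar C.$$
Then $[M_1,T]\le M$. The abelian group $N/C$ has rank at most $\dim W^*$. So $M/M_0$ has bounded rank and bounded exponent, and hence bounded order.

Form the semidirect product $M_1\rtimes T$ and its normal $p$-subgroup $P_2=M\rtimes T$. Let $\tau$ be the automorphism of $P_2$ induced by conjugation by $\bar a\in M_1$. It commutes with the natural action of $A$, and $\tau^n=1$. Thus $E=A\times\mathbb Z/n$ acts on $P_2$, leaving $M_0$ invariant. By coprime action, $C_{P_2}(A_{p'})$ has rank at most $2\rho$.

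Theorem 3.1 gives an $E$-invariant $R_2\le P_2$ such that $T_2=R_2/(R_2\cap M_0)$ is abelian of unbounded order. The natural map $T_2\to T$ has kernel of order at most $|M:M_0|$. This kernel contains $[T_2,\tau]$, so $C_{T_2}(\tau)$ has bounded index in $T_2$. Its image $T_3$ in $T$ is therefore an $A$-invariant subgroup of unbounded order. Let $R_3$ be the preimage of $T_3$ in $R$.

For $u\in M$ and $x\in T$ we have $[ux,\tau]=(\bar a^x)^{-1}\bar a$. Consequently every $x\in R_3$ satisfies $\bar a^x\in\bar aM_0$. As $N'\le C$, this gives $a^x\in a[N,a]C$. Since $N/C$ is abelian, every element of $[N,a]$ is congruent modulo $C$ to $[a,v]$ for some $v\in N$. Hence $a^x$ acts on $W$ in the same way as some $a^v$ with $v\in N$.

Because $W$ is special, $a^v$ fixes a non-zero vector of $W$. Therefore $a$ fixes a non-zero vector of $Wx^{-1}$, for every $x\in R_3$. By (5), $|WR_3|$ is unbounded. By (6), unboundedly many blocks are special, a contradiction. ∎

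**Theorem 4.3.** *Let $G$ be soluble with a Hall system of $A$-invariant subgroups, and let $C_G(A)$ have rank at most $r$. Suppose that either*

(a) *$V$ is an irreducible $\mathbb C[GA]$-module with $0<\dim C_V(A)\le d$, or*

(b) *$V$ is an irreducible $\mathbb F_p[GA]$-module, for any prime $p$, with $0<\dim C_V(A_{p'})\le d$.*

*Then $\dim V$ is $(n,r,d)$-bounded.*

*Proof.* (a) From the Hall system take the Hall $\pi(n)'$-subgroup $H_0$ and the Sylow subgroups $H_1,\dots,H_\omega$ for the primes dividing $n$. Every element of $G$ is uniquely a product $x_0x_1\cdots x_\omega$ with $x_i\in H_i$.

Give $V$ an invariant Hermitian inner product and choose a unit vector $u\in C_V(A)$. Decompose the $H_iA$-submodule generated by $u$ into irreducible summands. The projection of $u$ to each summand is a non-zero $A$-fixed vector, so there are at most $d$ summands. Each has bounded dimension: use (HI) for $i=0$, and Lemma 2.1(a) with Proposition 4.2 for $i>0$. Thus each orbit $uH_i$ lies in a subspace of dimension at most $D$, where $D$ is $(n,r,d)$-bounded.

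Put $\varepsilon=1/(2\omega+2)$. The unit sphere of $\mathbb C^D$ is a union of $k$ sets of diameter at most $\varepsilon$, where $k$ depends only on $D$ and $\omega$. By the pigeonhole principle, there are at least $|H_i|/k$ elements $x\in H_i$ whose vectors $ux$ are pairwise within distance $\varepsilon$. Multiplying on the right by the inverse of one of them, we obtain at least $|H_i|/k$ elements $x_i\in H_i$ with $\|ux_i-u\|\le\varepsilon$.

A product $g=x_0\cdots x_\omega$ of such elements satisfies $\|ug-u\|\le1/2$, and hence $|(ug,u)|\ge1/2$. The Schur orthogonality relations now give
$$\frac1{\dim V}=\frac1{|GA|}\sum_{g\in GA}|(ug,u)|^2\ge\frac1{4nk^{\omega+1}}.$$

(b) Over a splitting field, $V$ is a direct sum of Galois conjugate irreducible modules. Each has non-zero $A_{p'}$-fixed space, so there are at most $d$ of them. Lift one by (FS) to an irreducible complex module $\widetilde V$. Then $0<\dim C_{\widetilde V}(A_{p'})\le d$.

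Let $\lambda$ be a linear character of $A$ occurring in $C_{\widetilde V}(A_{p'})$, regarded as a character of $GA$. Now apply (a) to $\widetilde V\otimes\lambda^{-1}$. ∎

## 5. The Fitting height of tame groups

We first treat groups of order divisible by two primes. We then average over Hall subgroups, following the approach of Busetto and Jabara [BJ, J]. The next lemma is a form of the Hall–Higman–Shult theorem.

**Lemma 5.1.** *Let $p\ne q$ be primes with $p$ odd. Let $\langle y\rangle$ be a cyclic $q$-group and $z\in\langle y\rangle$ an element of order $q$. Suppose that $\langle y\rangle$ acts on a $p$-group $R=[R,z]$. Let $V$ be an $R\langle y\rangle$-module over an algebraically closed field of characteristic zero, with $C_V(y)=0$ and $[V,R]\ne0$.*

*Then $q=2$, and $\langle y\rangle$ has a subgroup $Y$ of order $p+1$. Moreover, $R'$ acts non-trivially on $V$, $[R',Y]$ acts trivially, and $C_{[V,R]}(Y)=0$.*

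*Proof.* Take an irreducible $R\langle y\rangle$-summand of $[V,R]$. As $\langle y\rangle$ is cyclic, this summand is induced from an $RY$-module $W$ that is irreducible for $R$, where $Y\le\langle y\rangle$. We have $C_W(Y)=0$, so $z\in Y$. Put $\bar R=R/C_R(W)\ne1$.

The element $z$ centralizes every $Y$-invariant abelian subgroup of $\bar R$. Otherwise $Y$ would have a regular orbit on the weight spaces of that subgroup in $W$, and hence a non-zero fixed vector. Since $\bar R=[\bar R,z]$, it follows from [As, (24.7)] that $\bar R$ is non-abelian special. Its centre consists of scalars, so it is extraspecial, say of order $p^{2j+1}$.

Every non-identity element of $Y$ acts fixed-point-freely on $\bar R/\bar R'$, because $z$ does. By [Hu, Satz V.17.13], the character of $Y$ on $W$ is a multiple of the regular character, plus or minus one linear character. The trivial character is absent and $\dim W=p^j>1$. Therefore $|Y|=p^j+1$.

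As $p$ is odd, $q=2$. Also $j=1$: for even $j$ we have $p^j+1\equiv2\pmod4$, and for odd $j>1$ the integer $(p^j+1)/(p+1)$ is odd and greater than $1$. So $|Y|=p+1$, and $Y$ is the same for all summands. On each translate $Wy^i$, the group $R'$ acts by scalars, not all trivial, and $Y$ has no non-zero fixed vector. The assertions follow. ∎

**Lemma 5.2.** *Let $p\ne q$ be primes with $p$ odd. Let $G$ be a tame $\{p,q\}$-group centralized by $A_{\{p,q\}'}$, and let $|A_q|=q^b$. Then $h(G)\le2b+2$ if $q$ is odd, and $h(G)\le4b+2$ if $q=2$.*

*Proof.* Let $P$ be an $A$-invariant Sylow $p$-subgroup, and let $\langle y\rangle$ be the group induced by $A_q$ on $P$. Recall that $O_{q,p}(G)$ is the intersection of the centralizers in $G$ of the chief $p$-factors. By tameness, $C_X(A_q)=0$ for every non-central chief $p$-factor $X$, since otherwise $A_p$ would fix a non-zero vector of $C_X(A_q)$.

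If $y=1$, all chief $p$-factors are central, so $G=O_{q,p}(G)$ and $h(G)\le2$. Otherwise take $z\in\langle y\rangle$ of order $q$ and put $R=[P,z]\trianglelefteq P$. By induction on the order of $y$, it suffices to show that
$$R\le O_{q,p}(G)\ \text{ if $q$ is odd},\qquad R\le O_{q,p,q,p}(G)\ \text{ if }q=2.$$

Let $X$ be a non-central chief $p$-factor. Extend scalars and apply (FS) to each irreducible summand. This lifts $X$ to a lattice $\Lambda_X$ for $GA/C_{GA}(X)$. An element acts trivially on $\Lambda_X$ exactly when it does so on $X$. Since $P$ covers $X$, the lattice is a $P\langle y\rangle$-module, and $y$ has no non-zero fixed vector in it. Thus Lemma 5.1 applies to the module spanned by $\Lambda_X$ whenever $R$ acts non-trivially on $X$.

If there is no such $X$, then $R\le O_{q,p}(G)$ and we are done. Otherwise $q=2$, the subgroup $Y$ of order $p+1$ exists, and $[R',Y]$ centralizes all chief $p$-factors. So $[R',Y]\le O_{q,p}(G)$.

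Suppose that $R$ acts non-trivially on a chief $p$-factor $X$ of $G/O_{q,p}(G)$. Since $P$ covers $X$ and $[P,R,R]\le R'$, the group $Y$ centralizes $[X,R,R]$. By Lemma 5.1, for each $x\in R$ the element $(x-1)\sum_{v\in Y}v$ annihilates $\Lambda_X$, and hence $X$. So $C_{[X,R]}(Y)=0$.

It follows that $[X,R,R]=0$. Then $R'$ acts trivially on $X$, and hence on $\Lambda_X$, contrary to Lemma 5.1. Therefore $R\le O_{q,p,q,p}(G)$. ∎

Put $h^-(G)=\max\{h(G)-1,0\}$. The following inequality is essentially that of [BJ].

**Lemma 5.3.** *Let $\pi_1,\dots,\pi_k$, with $k\ge3$, be disjoint sets of primes covering the prime divisors of the order of a soluble group $G$. If $G_i$ is a Hall $\pi_i'$-subgroup, then*
$$(k-2)\,h^-(G)\le\sum_{i=1}^k h^-(G_i).$$

*Proof.* A *tower* is a sequence $P_1,\dots,P_h$ of subgroups such that $P_j$ is a $p_j$-group, $p_j\ne p_{j+1}$, each term normalizes all later terms, and $[P_1,P_2,\dots,P_h]\ne1$. Put $C_h=1$ and $C_j=C_{P_j}(P_{j+1}/C_{j+1})$. The last condition is then equivalent to all $P_j/C_j$ being non-trivial. The Fitting height is the maximum length of a tower ([T]; see [CJS, §3]).

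Deleting a term preserves the commutator condition. This is clear for the first and last terms. For an intermediate term $P_j$, put $X=[P_1,\dots,P_{j-1}]$. If $X$ centralized $P_{j+1}/C_{j+1}$, then so would $[X,P_j]$, which is false.

Take a tower of length $h(G)$. Delete the terms with $p_j\in\pi_i$, and then keep one term from each run of terms with equal primes. The result is a tower lying in a conjugate of $G_i$. So $h^-(G_i)$ is at least the number of $j$ with $p_j,p_{j+1}\notin\pi_i$. Each $j<h(G)$ is counted for at least $k-2$ values of $i$. ∎

**Theorem 5.4.** *If $G$ is tame, then $h(G)\le\beta$.*

*Proof.* Write $n=p_1^{\alpha_1}\cdots p_\omega^{\alpha_\omega}$ with $p_1<\dots<p_\omega$. Put $\pi_i=\{p_i\}$ for $i\geq1$, and put $\pi_0=\pi(n)'$ and $\alpha_0=0$. Fix a Hall system as in Lemma 2.2. For $J\subseteq\{0,\dots,\omega\}$, let $H_J$ be its member for the primes in $\bigcup_{i\in J}\pi_i$. Define
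$$G_J=C_{H_J}\Big(\prod_{i\notin J}A_{\pi_i}\Big),\qquad \Psi(J)=h^-(G_J)+2\sum_{i\in J}\alpha_i.$$
Each $G_J$ is $A$-invariant, and therefore tame.

Let $i\in J$. By coprime action, $G_J\cap H_{J\setminus\{i\}}$ is a Hall $\pi_i'$-subgroup of $G_J$. The fixed-point subgroup of $A_{\pi_i}$ in it is $G_{J\setminus\{i\}}$. For $|J|\ge3$, Lemma 5.3 and (T) give
$$(|J|-2)h^-(G_J)\le\sum_{i\in J}\big(h^-(G_{J\setminus\{i\}})+2\alpha_i\big).$$
Equivalently, $(|J|-2)\Psi(J)\le\sum_{i\in J}\Psi(J\setminus\{i\})$. Each pair in $J$ lies in $|J|-2$ of the sets $J\setminus\{i\}$. Induction on $|J|$ therefore yields
$$h^-(G)+2\alpha\le\sum_{0\le i<j\le\omega}\Psi(\{i,j\}).\tag{7}$$

In $G_{\{0,j\}}$ all chief $p_j$-factors have non-trivial fixed points, so they are central. Hence this group has a normal $p_j$-complement. The fixed-point subgroup of $A_{p_j}$ in the complement is tame and centralized by $A$, so it is nilpotent. By (T), $h(G_{\{0,j\}})\le2\alpha_j+2$. Together with Lemma 5.2, this gives
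$$\Psi(\{0,j\})\le4\alpha_j+1,\qquad
\Psi(\{i,j\})\le\begin{cases}3\alpha_i+3\alpha_j+1&\text{if }2<p_i<p_j,\\ 6\alpha_i+2\alpha_j+1&\text{if }2=p_i<p_j.\end{cases}$$

Put $u=\omega-1$, so that $0\le u\le\alpha-1$. The right-hand side of (7) is at most
$$4\alpha+\omega+3u\alpha+\binom\omega2+\eta,$$
where $\eta=0$ for odd $n$, and $\eta=\sum_{j>1}(3\alpha_1-\alpha_j)$ for even $n$. In both cases $\eta\le u(3(\alpha-u)-1)$. Therefore
$$h(G)\le2+2\alpha+6u\alpha-\tfrac12(5u^2-u).$$
This is at most $6\omega\alpha$. It is increasing in $u$ on $[0,\alpha-1]$, and at $u=\alpha-1$ it equals $4\alpha^2-\tfrac12(\alpha-1)(\alpha-2)\le4\alpha^2$. ∎

A soluble group with $C_G(A)=1$ is tame, so Corollary C follows.

## 6. Proofs of the main theorems

**Proposition 6.1.** *Let $\pi\supseteq\pi(n)$ be a finite set of primes. Let $G$ be soluble with $h(G)\le h$, and let $C_G(A)$ have rank at most $r$. Then $G$ has an $A$-invariant normal $\pi$-tame subgroup of $(\pi,n,r,h)$-bounded index.*

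*Proof.* Here "bounded" means $(\pi,n,r,h)$-bounded. We need not ensure normality, since we can take the core at the end.

Use induction on $h$, the case $h=0$ being trivial. Put $F=F(G)$. By Lemma 2.1(b), $C_{G/F}(A)$ has bounded rank. By induction, after passing to an $A$-invariant subgroup of bounded index containing $F$, we may assume that $G/F$ is $\pi$-tame. By Lemma 2.2, $G/F$ has an invariant Hall system.

Fix $p\in\pi$ and put $P=O_p(F)$ and $B=A_{p'}$. By Lemma 2.1(a), $C_P(B)$ has bounded rank $\rho$. Take a chief series through $P$, and let $V_1,\dots,V_k$ be its factors inside $P$ that have non-trivial $A$-fixed points. Each $V_i$ is an irreducible $\mathbb F_p[(G/F)A]$-module with $0<\dim C_{V_i}(B)\le\rho$. By Theorem 4.3(b), each $|V_i|$ is bounded.

The number $k$ need not be bounded. Nevertheless, we show that a subgroup of bounded index centralizes all the $V_i$.

Let $J/F$ be an $A$-invariant Hall $p'$-subgroup of $G/F$. Intersect $J$ with a Hall $p'$-subgroup of $JB$ containing $B$. This gives a $B$-invariant Hall $p'$-subgroup $H$ of $G$.

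Choose $0\ne v_i\in C_{V_i}(B)$. The $p'$-group $C_H(V_i)B$ fixes $v_i$, so it centralizes some preimage $x_i\in P$ of $v_i$. The $p$-group $\langle x_1,\dots,x_k\rangle$ lies in $C_P(B)$. By the Burnside basis theorem, it is generated by the $x_i$ with $i$ in some set $I$ of size at most $\rho$. Put
$$G(p)=\bigcap_{i\in I}C_G(V_i).$$
This is an $A$-invariant normal subgroup of bounded index containing $F$. Its Hall $p'$-subgroup $H_0=H\cap G(p)$ centralizes the $x_i$ with $i\in I$. It therefore centralizes every $x_i$, and so fixes every $v_i$.

Each $V_i$ is a completely reducible $G(p)$-module. So some irreducible summand $S$ has a non-zero $H_0$-fixed vector. Then $S$ is a quotient of the permutation module of $G(p)$ on the cosets of $H_0$. On restriction to a Sylow $p$-subgroup this module is regular, so all its proper submodules lie in the augmentation submodule. Hence $S$ is the trivial module. Thus $C_{V_i}(G(p))$ is a non-zero $GA$-submodule, and $G(p)$ centralizes $V_i$.

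The subgroup $\bigcap_{p\in\pi}G(p)$ has bounded index and is $\pi$-tame. ∎

The following observation removes the dependence on the height.

**Reduction.** *For soluble groups, it suffices to prove Theorem A or B when $h(G)\le k+1$, where $k=\beta$ or $k=2\beta+1$, respectively.*

Indeed, $X=F_{k+1}(G)$ inherits the hypotheses, and $F_k(X)=F_k(G)$. A bound for $|X:F_k(X)|$ is thus a bound for the order of the Fitting subgroup of $G/F_k(G)$. That subgroup contains its centralizer, so $|G:F_k(G)|$ is bounded.

**Proof of Theorem A.** By [H] we may replace $G$ by its soluble radical. By the reduction, we may assume that $h(G)\le\beta+1$.

Let $\pi$ consist of the primes dividing $n$ and the primes not exceeding $m$. Proposition 6.1 gives a normal $\pi$-tame subgroup $G_1$ of $(m,n)$-bounded index. On each chief factor of $G_1$, the group $A$ has at most $m$ fixed points. So a chief factor with a non-trivial fixed point is a $\pi$-group. Thus $G_1$ is tame, and Theorem 5.4 gives $G_1\le F_\beta(G)$. ∎

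**Proof of Theorem B.** Here "bounded" means $(n,r)$-bounded. By the reduction, assume that $h(G)\le2\beta+2$. By Proposition 6.1, we may also assume that $G$ is $\pi(n)$-tame. It then has an invariant Hall system.

Let $V$ be a chief $p$-factor with $C_V(A)\ne0$, for any prime $p$. By the two parts of Lemma 2.1, $\dim C_V(A_{p'})$ is bounded. By Theorem 4.3(b), $\dim V$ is bounded, independently of $p$. By (L), $G/C_G(V)$ has an abelian normal subgroup of bounded index.

Hence there is a bounded integer $e$ such that $(G^e)'$ centralizes all these factors $V$, where $G^e$ is the subgroup generated by the $e$-th powers. So $(G^e)'$ is tame, and Theorem 5.4 gives $h(G^e)\le\beta+1$.

The group $C_{G/G^e}(A)$ has bounded exponent, and it has bounded rank by Lemma 2.1(b). By (R), its order is bounded. By Theorem A, $F_\beta(G/G^e)$ has bounded index. Its preimage in $G$ has Fitting height at most $2\beta+1$. ∎

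**Proof of Corollary D.** The group $G$ is locally finite. Let $g$ be the given element and put $k=2\beta+1$. By Theorem B, the indices $|H:F_k(H)|$ are bounded as $H$ runs over the finite subgroups containing $g$. Choose $H_0$ for which this index is largest.

For finite subgroups $H_0\le H\le H_1$ we have $H\cap F_k(H_1)\le F_k(H)$, and maximality forces equality. Hence
$$N=\bigcup_{H_0\le H\text{ finite}}F_k(H)$$
is a normal subgroup of finite index. For each $j$, take the union of the $j$-th terms of the lower nilpotent series of these groups $F_k(H)$. These unions are normal in $G$. They form a series of $N$ of length at most $k$ with locally nilpotent factors. Finally, $G/N$ is finite and soluble. ∎
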